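\documentclass[11pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\renewcommand{\O}{{\cal O}}
\newcommand{\X}{{\cal X}}
\renewcommand{\L}{{\cal L}}
\newcommand{\PP}{{\bf P}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\ord}{{\rm ord}\,}
\newcommand{\dlog}{{\rm dlog}\,}

\begin{document}
\title{Integral models at arbitrary level:\\ singularities bounded by the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a smooth projective variety over a $p$-adic field has, after a finite extension of the base, a normal projective model with reduced special fiber whose multiplicities and local discriminant orders are bounded in terms of the dimension alone. The generic fiber is not modified and $p$ is arbitrary. For Shimura varieties this gives models that obey one bound at all primes and all levels.

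\medskip
\noindent{\sl 2020 Mathematics Subject Classification:} Primary 14G20, 14G35; Secondary 14L24, 13A35.
\end{abstract}

\section{Introduction}

To study a Shimura variety at a prime of bad reduction one needs a flat integral model whose singularities are under control. At parahoric level this control comes from local models. Pappas and Rapoport [PR1] treated groups obtained by ramified restriction of scalars, and their splitting models show how much is gained by enlarging the base field first. Regular and semistable models are now known in a number of parahoric cases, comp.\ [YZZ], and [PR2] begins a theory for level structures of type $\Gamma_1(p)$.

At deeper level the natural models degenerate more and more. For example, in the Katz--Mazur model of $X(p^n)$ over ${\bf Z}_p[\zeta_{p^n}]$, there are $p^n+p^{n-1}$ components through each supersingular point [KM]. The semistable reduction conjecture predicts that this growth disappears after a base extension and a change of model. In particular, it predicts models whose singularities are bounded in terms of the dimension. In this paper we prove such a bound, for all varieties and all primes.

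Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p>0$. For $d\geq1$ set
\begin{equation}\label{const}
c=(d+1)!+1,\qquad b=(d+3)c+1,\qquad C=2(d+1)b^4 .
\end{equation}

\medskip\noindent
{\bf Theorem A:} {\it Let $X$ be a smooth, projective and geometrically connected variety of dimension $d$ over $K$. There are a finite extension $K'/K$ and a normal, flat, projective $\O_{K'}$-scheme $\X$ with generic fiber $X\otimes_KK'$ which has the following properties.

\smallskip
a) The geometric special fiber $Y$ is reduced, and its multiplicity at every point is at most $b$.

\smallskip
b) Let $O$ be the completed strict henselization of $\O_{K'}$, with uniformizer $\pi$. The completed local ring of $\X\otimes O$ at any closed point of $Y$ is the normalization of a ring
$$O[[x_1,\ldots,x_d]][z]/(P).$$
Here $P$ is monic of degree at most $b$, and the discriminant of $P$, taken modulo $\pi$, is a non-zero power series of order at most $C$.}

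\medskip
Part b) implies that through each closed point of $Y$ there is a curve section whose underlying reduced curve has $\delta$-invariant at most $C/2$. This does not follow from a). Indeed, for $p\nmid N$ the curve
\begin{equation}\label{example}
z^p-\pi^{p-1}z=x^N
\end{equation}
has reduced special fiber of multiplicity at most $p$, and its generic fiber is even \'etale over the $x$-line. Nevertheless $\delta=(p-1)(N-1)/2$ is unbounded.

The local projections in b) have a global counterpart.

\medskip\noindent
{\bf Theorem B:} {\it There is a constant $C'$, depending only on $d$, with the following property. After an unramified extension of $K'$, the model of Theorem A admits a finite morphism $\psi:\X\to\PP^d_{\O_{K'}}$ such that $\psi$ is \'etale at the generic points of $Y$, all local degrees of $\psi$ are at most $C'$, and the special fiber of the discriminant divisor of $\psi$ has multiplicity at most $C'$ everywhere.}

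\medskip
These results fall short of semistable reduction. We do not show that $\X$ is Cohen--Macaulay, and we do not compute its nearby cycles.

The closest earlier result is due to Mumford [Mu], \S3. He bounded the multiplicities of Chow semistable limits, essentially by $(d+1)!$, using projection from a point as in Albanese's method. By Donaldson's theorem [D1], this applies to canonically polarized varieties. Theorem A removes the stability hypothesis and adds the bound b), which is the main point. De Jong's theorem [dJ] gives semistable models, but of an alteration of $X$. Normal Cohen--Macaulay modifications are constructed in [Mac]. The report [JS] sketches a resolution of singularities over fields of large characteristic, and records an announcement for all characteristics. Such absolute results do not produce reduced special fibers.

\smallskip
Let us describe the proof. Fix a sufficiently ample line bundle $L$ on $X$. Each lattice $\Lambda$ in $H^0(X_{\bar K},L)$ defines a normalized model, and we choose $\Lambda$ so as to minimize
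$$\Psi(\Lambda)=M(\Lambda)+(d+2)\,h(\Lambda)+b\,\ell(\Lambda).$$
Here $h$ is the height of the Chow form, $\ell$ is a covolume, and $M$ is the degree of the relative canonical divisor of the model. The term $M$ is the main part of the non-archimedean Mabuchi functional, or modular height; for this functional and the idea of minimizing it see [WX], [O], [BHJ].

In Part I we show that the minimum exists. The lower bound comes from Bergman kernels, by the argument of [D2], and the minimum is attained thanks to Langer's boundedness theorem [La]. Comparing $\Lambda$ with the lattices obtained by projecting from a point then gives a numerical inequality at each point of $Y$.

In Part II we convert this inequality into functions on $\X$. The difficulty is that $Y$ may have small depth, and that the sections of $L$ may map a component of $Y$ inseparably, as $x$ does in (\ref{example}). We construct differential forms of bounded order on $Y$ by Frobenius and Castelnuovo--Mumford regularity, following an idea of [Ke], [ST]. We lift them to $\X$ by Bhatt's theorem [Bh], as in the restriction theorems of [MS]. The required functions are obtained from ratios of these forms. The last section states the consequence for Shimura varieties.

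\section{General notations}\label{notations}

Let $\bar K$ be an algebraic closure of $K$, with valuation $v$, absolute value $|\cdot|=e^{-v}$, valuation ring $\bar\O$ and residue field $k$. We replace $K$ by finite extensions without comment. For $d=1$, both theorems follow from the stable reduction theorem, so we assume $d\geq2$.

\smallskip
{\sl A differential form.} Embed $X$ in a projective space of dimension $>d$, with general coordinates $Z_i$. The union $H$ of the coordinate hyperplane sections has normal crossings, and $\Omega^d_X(\log H)$ is ample. This line bundle is generated by the $d$-fold products of the forms $\dlog(Z_i/Z_0)$. Let $\theta_0$ be a general ${\bf Z}$-linear combination of these products. By Bertini's theorem,
$$\dv\theta_0=D-H$$
with $D$ smooth and connected.

\smallskip
{\sl Lattices and models.} Let $L$ be very ample; it will be fixed in \S\ref{lower}. Set
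$$V=H^0(X_{\bar K},L),\qquad N=\dim V,\qquad n=(L^d).$$
A {\it lattice} is the $\bar\O$-span $\Lambda$ of a basis of $V$. Let $\X_\Lambda$ be the normalization of the closure of $X_{\bar K}$ in $\PP(\Lambda)$, and let $\L$ be the pull-back of $\O(1)$. By the reduced fiber theorem [BLR], $\X_\Lambda$ comes by base change from a normal projective model over some $\O_{K'}$, and its special fiber $Y_\Lambda$ is reduced.

Thus $\X_\Lambda$ is smooth at the generic point of each component $T$ of $Y_\Lambda$. The local ring there is a valuation ring, and we denote by $v_T$ its valuation, which extends $v$. For a rational $d$-form $\theta$, we define $v_T(\theta)$ by dividing $\theta$ by a local generator of $\Omega^d_{\X_\Lambda/\bar\O}$. Every non-zero rational function is a constant times a unit at $T$, and therefore
\begin{equation}\label{pos}
v_T(\theta_0)\geq0 .
\end{equation}
Set $\deg T=(\L^d\cdot T)$, so that $\sum_T\deg T=n$. The $v_T$ are exactly those real valuations extending $v$ whose center on $\PP(\Lambda)_k$ has dimension $d$.

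\smallskip
{\sl Chow forms.} For a polynomial $F$ on $V^r$, let $\|F\|_\Lambda$ be the largest absolute value of its coefficients in a basis of $\Lambda$. This norm is multiplicative and extends to rational functions. Let $R$ be the Chow form of $X$, a polynomial on $V^{d+1}$. For a divisor $E$ on $X$, let $R_E$ be its Chow form, a rational function on $V^d$. We set
$$h(\Lambda)=\log\|R\|_\Lambda,\qquad h_E(\Lambda)=\log\|R_E\|_\Lambda .$$
These functions are defined up to additive constants. We use three standard facts.

\smallskip
(i) A Chow form of norm $1$ reduces to the Chow form of the specialized cycle.

(ii) Let $Z$ be an effective $r$-cycle in a projective space, and let $U$ be the space of linear forms vanishing at a point $\bar y$. The Chow form of $Z$ vanishes along $U^{r+1}$ to order ${\rm mult}_{\bar y}Z$.

(iii) For $g\in\bar K(X)^\times$, the product of the values of $g$ at the $n$ points $\lambda_1=\cdots=\lambda_d=0$ is a Chow form of $\dv g$, as a function of $\lambda\in V^d$.

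\smallskip\noindent
If $\lambda\in\Lambda^d$ has general reduction, then $\deg T$ of the $n$ points in (iii) specialize to general points of $T$. Hence
\begin{equation}\label{PL}
h_{\dv g}(\Lambda)+\sum_T\deg T\cdot v_T(g)\quad\hbox{is independent of }\Lambda .
\end{equation}

Finally, fix a lattice $\Lambda_0$. For $\Lambda\subset\Lambda_0$, let $\ell(\Lambda)\geq0$ be the valuation of the determinant of the inclusion.

\part{}

\section{A lower bound for Chow forms}\label{lower}

\begin{prop}\label{chow}
Let $L_0$ be ample and let $L=L_0^r$ with $r$ sufficiently large. Then $h+c\,\ell$ and $h_D+c\,\ell$ are bounded below on the set of lattices $\Lambda\subset\Lambda_0$.
\end{prop}

\begin{proof}
Write $R$ in a basis $(s_i)$ of $V$. The {\it weight} $\alpha\in{\bf N}^N$ of a monomial records its degrees in the coordinates that belong to the various $s_i$. We first show:

\smallskip
$(*)$ For every basis, the convex hull of the weights occurring in $R$ contains a point all of whose coordinates are $\leq c$.

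\smallskip
This statement is algebraic, so we may work over ${\bf C}$. By separation of convex sets, it is enough to show that $\min_\alpha\langle\alpha,u\rangle\leq c\sum u_i$ for all $u\in{\bf N}^N$. The left hand side depends only on the filtration of $V$ by the spans of $\{s_i\ |\ u_i\leq a\}$. Choose a positive hermitian metric on $L_0$, with curvature $\omega$. We may then assume that $(s_i)$ is orthonormal for the $L^2$-product with volume form $\omega^d$. We have
\begin{equation}\label{moment}
\min_\alpha\langle\alpha,u\rangle\ \leq\ (d+1)\int_X\frac{\sum u_i|s_i|^2}{\sum|s_i|^2}\ \omega_{FS}^d .
\end{equation}
Indeed, the logarithm of the Chow norm of $R$ in the basis $(t^{u_i}s_i)$ is a convex function of $\log|t|$. The two sides of (\ref{moment}) are its slopes at $t=0$ and at $t=1$; see [Z], [D2].

By the theorem of Tian and Zelditch [T], [Ze], we have, uniformly on $X$ as $r\to\infty$,
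$$\sum|s_i|^2=\frac{N}{(L_0^d)}\,(1+o(1)),\qquad \omega_{FS}^d=r^d\omega^d\,(1+o(1)).$$
Both expressions are independent of the orthonormal basis. Hence the right hand side of (\ref{moment}) is $(d+1)\frac nN(1+o(1))\sum u_i$. Since $n/N\to d!$, this proves $(*)$.

Call a set $\Sigma$ of monomials {\it good} if the convex hull of its weights contains a point as in $(*)$. Let $P_\Sigma$ be the product of the corresponding coefficients of $R$; it is a regular function on the variety ${\rm GL}_N$ of bases. By $(*)$, the $P_\Sigma$ with $\Sigma$ good generate the unit ideal. Regular functions are bounded on ${\rm GL}_N(\bar\O)$. So there is $\epsilon>0$ such that, for each basis of $\Lambda_0$, all coefficients in some good set have absolute value $\geq\epsilon$.

Any $\Lambda\subset\Lambda_0$ has a basis $(t_is_i)$, where $(s_i)$ is a basis of $\Lambda_0$ and $|t_i|\leq1$. Therefore
$$\|R\|_\Lambda\ \geq\ \epsilon\max_{\alpha\in\Sigma}|t^\alpha|\ \geq\ \epsilon\prod|t_i|^c .$$
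This is the claim for $h$.

The same argument applies to $D$ and $H^0(D_{\bar K},L)$. For large $r$ this space is a quotient of $V$, and passing to the quotient does not increase $\ell$. This gives the claim for $h_D$.
\end{proof}

From now on $L$ is fixed as in the proposition.

\section{The minimizing lattice}

\begin{Definition}
For a lattice $\Lambda\subset\Lambda_0$ we set
$$M(\Lambda)=h_D(\Lambda)-h_H(\Lambda)+\sum_T\deg T\cdot v_T(\theta_0),\qquad \Psi=M+(d+2)h+b\,\ell .$$
\end{Definition}

By (\ref{PL}), for any non-zero rational $d$-form $\theta$ we have
\begin{equation}\label{anytheta}
M(\Lambda)=h_{\dv\theta}(\Lambda)+\sum_T\deg T\cdot v_T(\theta)+{\rm const}.
\end{equation}
The function $h_H$ is bounded above for $\Lambda\subset\Lambda_0$. So (\ref{const}), (\ref{pos}) and Proposition \ref{chow} give
\begin{equation}\label{coercive}
\Psi\ \geq\ \ell-{\rm const}.
\end{equation}

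\begin{prop}\label{min}
The function $\Psi$ attains its minimum.
\end{prop}

To prove this we express $M$ through a bounded amount of algebraic data. Call a basis $s_0,\ldots,s_{N-1}$ of $\Lambda$ {\it finite} if $|R(s_0,\ldots,s_d)|=\|R\|_\Lambda$. This means that $s_0,\ldots,s_d$ define a finite morphism $\sigma:\X_\Lambda\to\PP^d_{\bar\O}$. Every lattice has a finite basis.

\begin{lemma}\label{regular}
There is an integer $j$ with the following property. For every lattice and every finite basis, the sheaf $\sigma_*\O_{Y_\Lambda}(j)$ is globally generated and has no higher cohomology.
\end{lemma}

\begin{proof}
The sheaf ${\cal A}=\sigma_*\O_{Y_\Lambda}$ on $\PP^d_k$ is torsion free. Its Hilbert polynomial is that of $(X,L)$.

Let ${\cal F}\subset{\cal A}$ be the maximal destabilizing subsheaf, of slope $\mu$. On $\PP^d_k$, the Frobenius pull-back of a semistable sheaf is semistable [MR]. Since ${\cal A}$ is reduced, the $p$-th power map is a non-zero homomorphism $F^*{\cal F}\to{\cal A}$. Hence $p\mu\leq\mu$, i.e.\ $\mu\leq0$.

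By [La], Theorem 4.2, the torsion free sheaves on $\PP^d_k$ with given Hilbert polynomial and with $\mu_{\max}\leq0$ form a bounded family. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{min}]
Let ${\cal U}$ be the affine $\bar K$-variety of pairs $(s,\varphi)$, where $s$ is a basis of $V$ with $R(s_0,\ldots,s_d)\neq0$, and $\varphi\in H^0(X_{\bar K},L^j)^n$. Put $t_i=s_i/s_0$ for $1\leq i\leq d$. Using the trace of differential forms along $\sigma$, set
$$G(s,\varphi)=\det\left(\frac{{\rm Tr}_\sigma(\varphi_a\varphi_{a'}\,s_0^{-2j}\,\theta_0)}{dt_1\wedge\cdots\wedge dt_d}\right)_{a,a'}\ \in\ \bar K(t_1,\ldots,t_d).$$
The non-zero polynomial $Q=R_H(s_1-t_1s_0,\ldots,s_d-t_ds_0)$ vanishes on $\sigma(H)$, and so $Q\theta_0$ has no pole along $H$. Hence $Q$ and $Q^nG$ are polynomials in $t$ whose coefficients are regular functions on ${\cal U}$. We write $\|G\|$ for the Gauss norm.

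Call $(s,\varphi)$ {\it admissible} if $s$ is a finite basis of a lattice $\Lambda\subset\Lambda_0$ and all $\varphi_a$ lie in $H^0(\X_\Lambda,\L^j)$. Over the generic point of $\PP^d_k$, the map $\sigma$ is a finite flat morphism of smooth $\bar\O$-schemes. There the trace identifies $\sigma_*\Omega^d$ with ${\cal H}om(\sigma_*\O,\Omega^d)$. It follows that, for admissible pairs,
$$-\log\|G(s,\varphi)\|\ \geq\ \sum_T\deg T\cdot v_T(\theta_0),$$
with equality if the $\varphi_a$ form a basis of $\sigma_*\L^j$ at that point. By Lemma \ref{regular}, such $\varphi$ exists for every finite basis.

It is therefore enough to show that
$$\tilde\Psi=h_D-h_H-\log\|G\|+(d+2)h+b\,\ell$$
attains its minimum on the admissible pairs. By (\ref{coercive}), we may impose a bound $\ell\leq\ell_0$.

The admissible pairs with $\ell\leq\ell_0$ are the $\bar K$-points of an affinoid domain in ${\cal U}$. Indeed, the conditions on $s$ are non-strict bounds on regular functions. So is the condition on $\varphi_a$, since it says that the characteristic polynomial of $\varphi_a/s_0^j$ over $\bar K[t]$ has integral coefficients. The set is bounded in ${\cal U}$, because $|\det s|$ and $\|R\|_\Lambda$ are bounded below, and because the $\varphi_a$ are also integral with respect to $\Lambda_0$.

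On this affinoid, $e^{-\tilde\Psi}$ has the form $\max|F_i|/\max|F'_{i'}|$, for finitely many regular functions, and the $F'_{i'}$ have no common zero. We conclude by the maximum principle on the rational subdomains where one of the $|F'_{i'}|$ is largest.
\end{proof}

\section{Projection from a point}\label{projection}

Let $\Lambda\subset\Lambda_0$ be any lattice. Write $\X$ for the corresponding model over $\O_{K'}$, write $Y=Y_\Lambda$, and let $O$ and $\pi$ be as in Theorem A. Let $\bar y\in\PP(\Lambda)(k)$ be a point in the image of $Y$.

Choose a basis $(s_i)$ of $\Lambda$ such that $s_1,\ldots,s_{N-1}$ vanish at $\bar y$. Let ${\mathfrak a}$ be the ideal on $Y$ generated by the $s_i/s_0$ with $i\geq1$. We choose the basis general enough that $x_i=s_i/s_0$, $1\leq i\leq d$, generate a reduction of ${\mathfrak a}$ at each $y\in Y$ above $\bar y$. This requires only an unramified extension of $K'$.

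Fix such a point $y$, and let $S$ be the completed local ring of $\X\otimes O$ at $y$. It is a normal domain, finite over $A=O[[x_1,\ldots,x_d]]$. The ring $\bar S=S/\pi S$ is reduced. The degree of $S$ over $A$ is the Samuel multiplicity
$$m_y=e({\mathfrak a};\O_{Y,y})\ \geq\ {\rm mult}_yY .$$

Let ${\cal V}_0$ be the valuation ring of the order valuation ${\rm ord}$ of $\bar A=k[[x]]$. Let ${\cal V}$ be its integral closure in the total ring of fractions of $\bar S$. Denote by $W_y$ the set of normalized discrete valuations given by the maximal ideals of ${\cal V}$. These are the Rees valuations of ${\mathfrak a}$ at $y$, and each is a divisorial valuation on a component of $Y$. For $w\in W_y$, let $e_w$ and $f_w$ be the ramification index and the residue degree over ${\cal V}_0$. Then
$$w({\mathfrak a})=e_w,\qquad \sum_{w\in W_y}e_wf_w=m_y .$$
For a rational $d$-form $\bar\theta$ on $Y$, let $a_w(\bar\theta)$ be one plus its order along the divisor $w$.

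Let $E$ be a Weil divisor on $\Spec S$ with no vertical component. Its direct image on $\Spec A$ has an equation $\gamma$, and we set $\mu_y(E)=\ord\bar\gamma$. If $E$ comes from $X$, then by the projection formula $\mu_y(E)$ is the multiplicity at $y$, with respect to ${\mathfrak a}$, of the specialization of $E$. If $g\in{\rm Frac}\,S$ is a unit at the generic points of $\Spec\bar S$, then taking norms gives
$$\mu_y(\dv g)=\sum_{w\in W_y}f_w\,w(\bar g).$$
Now let $\theta$ be a $d$-form with coefficient in ${\rm Frac}\,S$ which is a generator at these generic points. By the last formula, the integer
\begin{equation}\label{kappa}
\kappa_y=\mu_y(\dv\theta)-\sum_{w\in W_y}f_w\,a_w(\bar\theta)
\end{equation}
does not depend on $\theta$. For a curve, $\kappa_y$ would be $2\delta$ minus the number of branches.

\begin{prop}\label{slope}
Let $\Lambda_t$ be the lattice with basis $ts_0,s_1,\ldots,s_{N-1}$. If $\varepsilon=v(t)>0$ is small enough, then
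$$\Psi(\Lambda_t)-\Psi(\Lambda)=\varepsilon\Big(b-\sum_{y\mapsto\bar y}\big(\kappa_y+(d+2)m_y\big)\Big).$$
\end{prop}

We first construct the new components of $Y_{\Lambda_t}$. Let $w\in W_y$ be a valuation on the component $T$. Choose $z_1,\ldots,z_d\in\bar K(X)$, units at $T$, such that $\bar z_1$ is a uniformizer for $w$ and $\bar z_2,\ldots,\bar z_d$ induce a separating transcendence basis of the residue field $k(w)$. Put $\dlog z=\dlog z_1\wedge\cdots\wedge\dlog z_d$. Then $a_w(\bar\theta)=w(\bar\theta/\dlog\bar z)$.

\begin{lemma}\label{annulus}
Let $\rho\in\bar K$, with $\delta=v(\rho)>0$ small. There is a valuation $v_{w,\delta}$ of $\bar K(X)$ extending $v$ with the following properties.

a) Its valuation ring is essentially smooth over $\bar\O$, and $\dlog z$ generates the module of $d$-forms. Its residue field is $k(w)(\xi)$, where $\xi$ is the class of $z_1/\rho$.

b) Let $v_T(g)=0$ and $w(\bar g)=i$. If $\delta$ is small enough, depending on $g$, then $g/\rho^i$ is a unit with residue $u\,\xi^i$. Here $u\in k(w)$ is the residue of $\bar g/\bar z_1^i$.
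\end{lemma}

\begin{proof}
Consider the rank two valuation composed of $v_T$ and $w$. Its valuation ring in $\bar K(z)$ is the increasing union, for $|a|\to1$ from below, of the local rings $B_a$ of
$$\bar\O[z_1,\ a/z_1,\ z_2^{\pm1},\ldots,z_d^{\pm1}]$$
at the generic point of the locus $z_1=a/z_1=0$ in the special fiber.

By the choice of $z$, the extension $\bar K(X)/\bar K(z)$ is unramified for both steps of this valuation. (This can be checked over a finite extension of $K$, where both steps are discrete.) Hence the valuation ring in $\bar K(X)$ is a union of local rings $B'_a$, essentially \'etale over $B_a$, with residue field $k(w)$.

For $0<\delta<v(a)$, the Gauss valuation ring for the variables $z_1/\rho,z_2,\ldots,z_d$ dominates $B_a$. The base change of $B'_a$ to this ring, localized at its unique point above the closed point, defines $v_{w,\delta}$. This gives a). For b), note that $g/z_1^i$ is a unit of $B'_a$ when $|a|$ is close to $1$.
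\end{proof}

\begin{proof}[Proof of Proposition \ref{slope}]
Clearly $\ell$ increases by $\varepsilon$. By facts (i) and (ii) of \S\ref{notations}, for small $\varepsilon$ and any fixed divisor $E$,
\begin{equation}\label{hslopes}
h(\Lambda_t)=h(\Lambda)-\varepsilon\sum_ym_y,\qquad h_E(\Lambda_t)=h_E(\Lambda)-\varepsilon\sum_y\mu_y(E).
\end{equation}

We now list the components of $Y_{\Lambda_t}$. On a component $T$ of $Y$, the reduction of $\Lambda_t$ is the linear system of the projection from $\bar y$. Its degree is $\deg T-\sum e_wf_w$, where $w$ runs over the valuations on $T$ in the sets $W_y$. If this number is positive, then $v_T$ gives a component of $Y_{\Lambda_t}$ of that degree.

Next let $w\in W_y$, and take $\rho$ with $\rho^{e_w}=t$, so that $\delta=\varepsilon/e_w$. By Lemma \ref{annulus} b), all $s_i/(ts_0)$ with $i\geq1$ are integral for $v_{w,\delta}$. Moreover, the residues of $x_1/t,\ldots,x_d/t$ generate a subfield of index $e_wf_w$ in $k(w)(\xi)$. Thus $v_{w,\delta}$ gives a component of degree at least $e_wf_w$.

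For small $\varepsilon$, the valuations we have found are distinct. Their degrees add up to at least $n$. Hence there are no other components, and the degree of $v_{w,\delta}$ is exactly $e_wf_w$.

By weak approximation, there is a form $\theta$ with $v_T(\theta)=0$ for all components $T$ of $Y$. By Lemma \ref{annulus}, $v_{w,\delta}(\theta)=\varepsilon\,a_w(\bar\theta)/e_w$. Now (\ref{anytheta}) and (\ref{hslopes}) give
$$M(\Lambda_t)-M(\Lambda)=-\varepsilon\sum_y\mu_y(\dv\theta)+\varepsilon\sum_y\sum_{w\in W_y}f_wa_w(\bar\theta)=-\varepsilon\sum_y\kappa_y .$$
The proposition follows.
\end{proof}

\part{}

\section{Lifting differential forms}\label{lifting}

We keep the notation of \S\ref{projection}, with $y$ fixed. Our goal is the following statement, in which the lattice is still arbitrary.

\begin{prop}\label{functions}
There is an integer $\nu$ with $0\leq\nu\leq\kappa_y+(d+1)m_y$ such that
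$$x_1^\nu\,{\cal V}\ \subset\ {\cal V}_0\cdot\bar S .$$
\end{prop}

Let $\omega_S$ be the module of $d$-forms on $\Spec S$ that are regular in codimension one. The trace identifies it with ${\rm Hom}_A(S,A)$, since both modules are reflexive and $\X$ is smooth in codimension one. In the same way we view ${\rm Hom}_{\bar A}(\bar S,\bar A)$ as a module of rational $d$-forms on $\Spec\bar S$. The natural map between these two modules is reduction of forms.

By a {\it branch} we mean the quotient of $\bar S$ by a minimal prime. A form on a branch is extended by zero to the other branches.

\begin{lemma}\label{lift}
For each branch $B$ there is a non-zero $B$-module ${\mathfrak t}_B$ of rational $d$-forms on $B$ which is stable under the Cartier operator, and whose elements are reductions of elements of $\omega_S$.
\end{lemma}

\begin{proof}
We write $(\ )^+$ for absolute integral closures and $H^i$ for local cohomology at the closed point. Let ${\cal N}$ be the kernel of $H^d(B)\to H^d(B^+)$. It is stable under Frobenius. It is a proper submodule, because the regular ring $\bar A$ is a direct summand of each of its finite extensions, so that $H^d(\bar A)$ injects into $H^d(B^+)$.

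Let ${\mathfrak t}_B\subset{\rm Hom}_{\bar A}(B,\bar A)$ be the annihilator of ${\cal N}$ under local duality. It is non-zero. It is stable under the Cartier operator, which is dual to Frobenius.

Multiplication by $\pi$ on $S$ gives an exact sequence
$$H^d(S)\longrightarrow H^d(\bar S)\longrightarrow H^{d+1}(S).$$
The dual of the second arrow is the reduction map on $\omega_S$. Hence a form lifts if it annihilates the image of $H^d(S)$.

Now we use Bhatt's theorem ([Bh], Theorem 5.1): if $S$ is an excellent normal local domain of residue characteristic $p$, then $H^i(S^+)=0$ for $i<\dim S$. The map $S\to B$ extends to a map $S^+\to B^+$. So $H^d(S)\to H^d(B^+)$ factors through $H^d(S^+)=0$. The image of $H^d(S)$ in $H^d(B)$ therefore lies in ${\cal N}$, and it is annihilated by ${\mathfrak t}_B$.
\end{proof}

Set ${\mathfrak t}=\bigoplus_B{\mathfrak t}_B$ and $\Omega^i=\Omega^i_{{\cal V}/k}$. The ${\cal V}$-module $\Omega^1$ is free of rank $d$.

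\begin{lemma}\label{generate}
The ${\cal V}_0$-module $x_1^d\,\Omega^d$ is generated by elements of ${\mathfrak t}$.
\end{lemma}

\begin{proof}
We work on one branch $B$, and write ${\cal V}$ for the corresponding factor. Let $\tilde B$ be the normalization of $B$. Choose a non-zero $\eta\in\Omega^d$ with $\tilde B\eta\subset{\mathfrak t}_B$.

Let $Z$ be the normalized blow-up of $\Spec B$ along $(x_1,\ldots,x_d)$. It comes with a finite morphism $\beta:Z\to\PP^{d-1}_{\bar A}$, and ${\cal V}$ is its semi-local ring at the generic points of the exceptional divisor. For $q=p^a$ put ${\cal G}=\beta_*F^a_*\O_Z$, so that
$${\cal G}(i)=\beta_*F^a_*\O_Z(iq).$$
If $q$ is large, Serre vanishing shows that ${\cal G}(i)$ has no higher cohomology for any $i\geq1$. Then ${\cal G}(d)$ is $0$-regular, and hence globally generated. At the generic point of $\PP^{d-1}_k$ this says that
$$x_1^{dq}\,{\cal V}={\cal V}_0^q\cdot H^0(Z,\O_Z(dq)),$$
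where ${\cal V}_0^q$ is the ring of $q$-th powers.

Multiply by $\eta$ and apply the $a$-th power of the Cartier operator ${\cal C}$. Since $H^0(Z,\O_Z(dq))\subset\tilde B$, we find that $x_1^d\,{\cal C}^a({\cal V}\eta)$ is generated over ${\cal V}_0$ by elements of ${\mathfrak t}_B$. Finally, ${\cal C}^a({\cal V}\eta)=\Omega^d$ as soon as $q$ exceeds the orders of $\eta$ at the maximal ideals of ${\cal V}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{functions}]
Let $\bar\omega_1,\ldots,\bar\omega_r\in{\mathfrak t}$ be generators as in Lemma \ref{generate}. A general $k$-linear combination $\bar\omega_0$ of them generates $x_1^d\Omega^d$ over ${\cal V}$. By Lemma \ref{lift}, we can lift each $\bar\omega_i$ to some $\omega_i\in\omega_S$.

The divisor of $\omega_0$ is effective and has no vertical component. Set $\nu=\mu_y(\dv\omega_0)\geq0$. Since $a_w(\bar\omega_0)=de_w+1$, formula (\ref{kappa}) gives
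$$\nu=\kappa_y+\sum_wf_w(de_w+1)\ \leq\ \kappa_y+(d+1)m_y .$$

Let $\gamma\in A$ be an equation for the direct image of $\dv\omega_0$, so that $\ord\bar\gamma=\nu$. On $\Spec S$ we have $\dv\gamma\geq\dv\omega_0$. As $S$ is normal, $\gamma\,\omega_i/\omega_0\in S$. The reductions of these elements lie in $\bar S$ and generate $\bar\gamma\,{\cal V}=x_1^\nu\,{\cal V}$ over ${\cal V}_0$.
\end{proof}

\section{The local structure of the model}\label{local}

We now prove Theorem A. Let $\Lambda$ minimize $\Psi$, as in Proposition \ref{min}, and let $\X$ be the corresponding model. By Proposition \ref{slope}, for every $\bar y$,
$$\sum_{y\mapsto\bar y}\big(\kappa_y+(d+2)m_y\big)\ \leq\ b .$$
By Proposition \ref{functions}, the summand for $y$ is at least $m_y+\nu>0$. Hence, at every closed point $y$ of $Y$,
\begin{equation}\label{main}
m_y\leq b,\qquad\kappa_y\leq b,\qquad x_1^b\,{\cal V}\subset{\cal V}_0\bar S .
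\end{equation}
The first inequality proves part a). For part b) we must change the parameters, because $\bar S$ can be inseparable over $\bar A$. We write $m=m_y$.

\smallskip
{\sl Separable parameters.} We have $d{\cal V}_0\subset x_1^{-1}\sum_i{\cal V}_0\,dx_i$. Differentiating the inclusion in (\ref{main}), we obtain
\begin{equation}\label{diff}
x_1^{b+1}\Omega^1\ \subset\ {\cal V}\cdot d\bar S .
\end{equation}
So there is a finite-dimensional $k$-vector space, spanned by the $x_i$ and by elements of $x_1^{b+2}\bar S$, whose differentials generate a module containing $x_1^{2b+3}\Omega^1$. Take $d$ general elements of this space. After a $k$-linear change they become $x'_1,\ldots,x'_d$ with
\begin{equation}\label{newx}
x'_i\equiv x_i\bmod x_1^{b+2}\bar S,\qquad w(dx'_1\wedge\cdots\wedge dx'_d)\leq d(2b+3)e_w
\end{equation}
for all $w\in W_y$. Here the order is taken in $\Omega^d$.

By Nakayama's lemma, the $x'_i$ and the $x_i$ generate the same ideal of $\bar S$. Thus $\bar S$ is finite of degree $m$ over $k[[x']]$, and it is generically \'etale by (\ref{newx}). Let ${\cal V}'_0$ be the ring of the order valuation of $k[[x']]$. Its integral closure is again ${\cal V}$, with the same $e_w$ and $f_w$.

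\smallskip
{\sl The discriminant.} The extension ${\cal V}/{\cal V}'_0$ is a finite flat complete intersection. So its different is the Fitting ideal of the relative differentials. By (\ref{newx}), its discriminant has order at most $d(2b+3)m$.

Substituting $x'$ for $x$ changes an element of ${\cal V}_0$ by an element of $x_1^{b+1}{\cal V}$. So (\ref{main}) gives
$$x_1^b\,{\cal V}\subset{\cal V}'_0\bar S+x_1^{b+1}{\cal V}.$$
By Nakayama's lemma, $x_1^b\,{\cal V}\subset{\cal V}'_0\bar S$. Therefore ${\cal V}'_0\bar S$ has colength at most $bm$ in ${\cal V}$, and its discriminant has order
$$\Delta\ \leq\ d(2b+3)m+2bm\ \leq\ (d+1)(2b+3)m .$$

\smallskip
{\sl A primitive element.} Choose a basis $u_1,\ldots,u_m\in\bar S$ of ${\cal V}'_0\bar S$ over ${\cal V}'_0$. Let $\iota_1,\ldots,\iota_m$ be the $k[[x']]$-algebra homomorphisms from $\bar S$ to an algebraic closure of ${\rm Frac}\,k[[x']]$, and extend ${\rm ord}$ to this field. The determinant of $(\iota_au_i)$ has order $\Delta/2$. So for each pair $a\neq a'$ there is an $i$ with $\ord(\iota_au_i-\iota_{a'}u_i)\leq\Delta/2$.

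A general $k$-linear combination $z$ of the $u_i$ then satisfies $\ord(\iota_az-\iota_{a'}z)\leq\Delta/2$ for all pairs. Its discriminant has order at most
$$m(m-1)\Delta/2\ \leq\ 2(d+1)b^4=C .$$

Finally, lift the $x'_i$ and $z$ to $S$. Then $S$ is finite of degree $m$ over $O[[x']]$. The characteristic polynomial $P$ of $z$ reduces to that of $z$ on $\bar S$, so its discriminant is as required. In particular, $z$ generates ${\rm Frac}\,S$, and $S$ is the normalization of $O[[x']][z]/(P)$. This proves Theorem A. \qed

\begin{Remark}
a) The restriction of $P$ mod $\pi$ to a general line in the $x'$-space defines a plane curve whose discriminant has order at most $C$. This gives the bound on the $\delta$-invariant stated in the introduction.

b) The proof of Proposition \ref{chow} works for any real $c>(d+1)!$. If we minimize $h+((d+1)!+\frac12)\ell$ instead of $\Psi$, then (\ref{hslopes}) gives a model with reduced special fiber and multiplicities at most $(d+1)!$. This is Mumford's bound, for arbitrary $X$. We do not claim part b) of Theorem A for that model.
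\end{Remark}

\section{Finite morphisms to projective space}

We prove Theorem B for the model of \S\ref{local}. Set $b'=b+2d+2$ and $J=bb'+1$. Choose a power ${\cal M}$ of $\L$ whose sections on $Y$ lift to $\X$ and separate $J$-jets at any $d+1$ distinct points. Let $\psi$ be given by lifts of $d+1$ general sections $\psi_0,\ldots,\psi_d$ on $Y$. These have no common zero, so $\psi$ is finite.

Fix $y\in Y(k)$, with maximal ideal $\m$, and fix $\psi_0$ with $\psi_0(y)\neq0$. Let $g_i$ be $\psi_i/\psi_0$ minus its value at $y$. As $\psi_1,\ldots,\psi_d$ vary, the $g_i$ run independently through a finite-dimensional space $\Gamma\subset\m$ which surjects onto $\m/\m^{J+1}$.

\begin{lemma}\label{codim}
Outside a closed subset of codimension $>d$ in $\Gamma^d$ we have:

a) the $g_i$ form a system of parameters of multiplicity at most $C_1=b(d+1)^d$;

b) $w(dg_1\wedge\cdots\wedge dg_d)\leq d\,b'e_w$ for all $w\in W_y$.
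\end{lemma}

\begin{proof}
Both conditions are open. So it is enough to check them at the generic point $g$ of a subvariety of codimension $\leq d$. Let $k_i$ be an algebraic closure of the field generated by the coefficients of $g_1,\ldots,g_{i-1}$. Then $g_i$ lies in no $k_i$-linear subspace of $\Gamma\otimes k_i$ of codimension $>d$. We argue by induction on $i$, working over $k_i$.

a) Let $Z$ be the cycle cut out near $y$ by $g_1,\ldots,g_{i-1}$. Let $u$ run over the Rees valuations of $\m$ on the components of $Z$. By Rees's formula [R], there are $n_u>0$ such that
$${\rm mult}_y(Z\cdot\dv g_i)=\sum n_u\,u(g_i),\qquad{\rm mult}_yZ=\sum n_u\,u(\m).$$
If $u(s)=u(\m)$, then $s,s^2,\ldots,s^{d+1}$ have distinct values. Hence the condition $u(g_i)>(d+1)u(\m)$ has codimension $>d$. So $g_i$ meets $Z$ properly, and it increases the multiplicity by a factor of at most $d+1$.

b) Suppose that $\zeta=dg_1\wedge\cdots\wedge dg_{i-1}$ has order $o$ at $w$. By (\ref{diff}), there is an $s$ in the maximal ideal of $\bar S$ with $w(\zeta\wedge ds)\leq o+(b+1)e_w$. Adding a general multiple of $x_1$, we can also arrange $w(s)\leq e_w$.

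The forms $\zeta\wedge d(s^a)$, with $a\leq2d+2$ prime to $p$, have at least $d+1$ distinct orders, all at most $o+b'e_w$. These orders do not change if we alter $s^a$ modulo $\m^{J+1}$. So the condition $w(\zeta\wedge dg_i)>o+b'e_w$ has codimension $>d$.
\end{proof}

Suppose that a) and b) hold at $y$. Then $\psi$ is \'etale at the generic points of the components through $y$. Let ${\cal R}$ be the ramification divisor of $\psi$ on $X$, and let $\bar{\cal R}$ be its specialization. Formula (\ref{kappa}), applied to a lift of $dg_1\wedge\cdots\wedge dg_d$, and (\ref{main}) give
$${\rm mult}_y\bar{\cal R}\ \leq\ \mu_y({\cal R})\ \leq\ \kappa_y+(d\,b'+1)m_y\ \leq\ C_2:=b(d\,b'+2).$$

Take $\theta$ as in the proof of Proposition \ref{slope}. Near $y$, the cycle $\bar{\cal R}$ is the specialization of $\dv\theta$ plus the divisor of $(dg_1\wedge\cdots\wedge dg_d)/\bar\theta$. It thus varies algebraically with the reduction of $\psi$. Hence the local degree of $\psi$ at $y$ and ${\rm mult}_y\bar{\cal R}$ are constructible functions of the pair $(\psi,y)$. Since $\dim Y=d$, Lemma \ref{codim} shows that for general $\psi$ they are bounded by $C_1$ and $C_2$ at all points $y$.

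Each element of $\m$ satisfies a Weierstrass polynomial of degree at most $C_1$ over $k[[g_1,\ldots,g_d]]$. So $\m^{C_1}$ is integral over the ideal $(g_1,\ldots,g_d)$. The point $y$ therefore contributes at most $C_1^{d-1}C_2$ to the multiplicity of $\psi_*\bar{\cal R}$, which is the special fiber of the discriminant divisor.

It remains to bound the number of points of $\bar{\cal R}$ in a fiber of $\psi$. Each of them is a singular point of $Y$, or a critical point of $\psi$ on the smooth locus of $Y$. Either condition has codimension at least one. Thus $d+1$ such points depend on at most $(d+1)(d-1)$ parameters, while having a common image imposes $d^2$ further independent conditions. So for general $\psi$ a fiber contains at most $d$ of them. Theorem B follows, with $C'=d\,C_1^{d-1}C_2$. \qed

\part{}

\section{Shimura varieties}

Let ${\rm Sh}_{\mathsf K}$ be a Shimura variety of dimension $d$ with neat level ${\mathsf K}$, over its reflex field $E$. Let $E_\nu$ be the completion of $E$ at a finite place. We make no assumption on the Shimura datum, on the ramification of the group, or on the component of ${\mathsf K}$ at $p$.

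\begin{cor}
Let $\overline{\rm Sh}_{\mathsf K}$ be a smooth projective compactification of ${\rm Sh}_{\mathsf K}$. Over the ring of integers of a finite extension of $E_\nu$, it has a normal flat projective model with geometrically reduced special fiber which satisfies the bounds of Theorems A and B. These bounds do not depend on the Shimura datum, on $\nu$, or on ${\mathsf K}$, but only on $d$.
\end{cor}

\begin{proof}
Apply the theorems to the geometric connected components. Their conclusions are preserved by further finite extensions of the base, because the special fibers are geometrically reduced. So we may use one extension for all components.
\end{proof}

Removing the closure of the boundary gives a model of ${\rm Sh}_{\mathsf K}$ with the same local properties.

\begin{Remark}
The splitting models of [PR1] represent a moduli problem. The models obtained here are the solution of a minimum problem and depend on choices. We do not know whether they can be chosen to dominate the models of parahoric level, or so that Hecke correspondences extend. We also do not know whether the stalks of their nearby cycles have bounded rank.
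\end{Remark}

\end{document}
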